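\documentclass[12pt,fleqn]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cone}{\operatorname{cone}}

\title{Universal affine Fourier restriction inequalities\\ for convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sj\"olin showed that, for $1\le p<4/3$, the Fourier transform of a function in $L^p(\R^2)$ can be restricted to a convex curve endowed with its affine arclength, with a bound independent of the curve. Whether convex hypersurfaces have a similar property is a question that goes back to work of Carbery and Ziesler. We prove that they do, in every dimension $N\ge3$ and for $1\le p\le 4/3$. The constant depends only on $N$, and no smoothness, finite type, or multiplicity assumption is made. When $N=3$, this is the endpoint Stein--Tomas inequality for the affine surface measure of an arbitrary convex surface. The proofs combine the disjointness of normal cones with the choice of an optimal linear position for the normals.
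\end{abstract}

\section{Introduction}
Let $S\subset\R^N$ be a smooth compact hypersurface, with surface measure $\sigma$ and Gaussian curvature $\kappa$. If $\kappa$ does not vanish, then the Stein--Tomas theorem \cite{To} gives
\begin{equation}\label{ST}
\|\widehat f\|_{L^q(\sigma)}\le C_S\|f\|_{L^p(\R^N)},\quad\text{for } 1\le p\le\frac{2(N+1)}{N+3}\ \text{ and }\ q=\frac{N-1}{N+1}\,p'.
\end{equation}
The constant depends on $S$, and the curvature assumption cannot be dropped \cite{IL}. If $\sigma$ is replaced with the \emph{affine surface measure} $d\mu=|\kappa|^{1/(N+1)}d\sigma$, then \eqref{ST} becomes invariant under affine maps, and one may hope for a constant that does not depend on $S$. In the plane, Sj\"olin \cite{Sj} proved such a universal inequality for convex curves, in the range $1\le p<4/3$.

\smallskip
Carbery and Ziesler \cite{CZ} took up this question for $N\ge3$. They showed that the condition $\kappa\ge0$ is not sufficient. They also observed that a universal inequality contains, up to a constant, the affine isoperimetric inequality, which holds for every convex body. This raised the problem of whether convexity alone is sufficient; see also \cite{AS,CKZ1}.

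\smallskip
Positive results are known for several classes of hypersurfaces. Surfaces of revolution satisfying additional conditions were treated in \cite{Ob2,AS,CKZ1,Sh,St}, and homogeneous or mixed homogeneous surfaces in \cite{CKZ2,Pa}. For smooth surfaces in $\R^3$, Li \cite{Li} obtained the $L^{4/3}\to L^2$ estimate with the weight $|\kappa|^{1/4+\eps}$. Lee and Oh \cite{LO} obtained the endpoint estimate with the correct weight for analytic convex hypersurfaces of finite type in $\R^3$ and $\R^4$, with a constant depending on the hypersurface. They use the decay of the Fourier transform of $\kappa^{1/2}\sigma$, which fails for general convex hypersurfaces \cite{CZ}.

\smallskip
The result closest to ours is due to Oberlin \cite{Ob3}. He proved, in every dimension, a weak type estimate at $p=4/3$. Its constant depends on the multiplicities of the Gauss map and of the map
\begin{equation}\label{Psi}
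\Psi\colon S^N\to(\R^N)^{N-1},\quad \Psi(x_1,\dots,x_N):=(x_1-x_2,\dots,x_1-x_N).
\end{equation}
Convexity does not control the multiplicity of $\Psi$. For instance, three suitable translates of the paraboloid in $\R^3$ share a parabola, and a $C^2$-small perturbation of the paraboloid breaks an arc of this parabola into arbitrarily many transversal intersection points.

\smallskip
\textit{The purpose of this article is to prove restriction inequalities whose only hypothesis is convexity, and whose constant depends only on the dimension.} By a \emph{convex set} we always mean a closed convex set $K\subsetneq\R^N$ with non-empty interior, possibly unbounded. By Alexandrov's theorem, $\kappa$ exists $\sigma$-a.e.\ on $\partial K$, and we set
\[
d\mu_K:=\kappa^{1/(N+1)}\,d\sigma .
\]
Our first theorem settles the universal Stein--Tomas problem in dimension three.

\begin{theo}\label{main3}
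There exists an absolute constant $C<\infty$ such that, for each convex set $K\subset\R^3$,
\[
\int_{\partial K}|\widehat f|^2\,\kappa^{1/4}\,d\sigma\le C\|f\|_{L^{4/3}(\R^3)}^2,\ \forall\, f\in\mathcal S(\R^3).
\]
\end{theo}

More generally, Sj\"olin's inequality holds in all dimensions $N\geq 3$, and the exponent $p=4/3$ is allowed.

\begin{theo}\label{mainN}
Let $N\ge3$. There exists $C_N<\infty$ such that, for each convex set $K\subset\R^N$, each $1\le p\le4/3$, and $q=(N-1)p'/(N+1)$,
\begin{equation}\label{univ}
\|\widehat f\|_{L^q(\mu_K)}\le C_N\|f\|_{L^p(\R^N)},\ \forall\, f\in\mathcal S(\R^N).
\end{equation}
\end{theo}

The value of $q$ is imposed by dilations. For $N=3$, the whole range of \eqref{ST} is covered. For $N\ge4$, we do not reach the exponents $4/3<p\le2(N+1)/(N+3)$. We do not obtain sharp constants in any dimension.

\smallskip
For an epigraph, the dual form of Theorem \ref{main3} is a Strichartz inequality that holds for every convex dispersion relation in two space variables.

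\begin{coro}
There exists an absolute constant $C<\infty$ such that, for each convex function $\phi$ on an open convex subset $\Omega$ of $\R^2$ and each $h\in C_c(\Omega)$,
\[
\Big\|\int_\Omega e^{2\pi i(x\cdot\xi+t\phi(\xi))}\big(\det D^2\phi(\xi)\big)^{1/8}h(\xi)\,d\xi\Big\|_{L^4_{x,t}(\R^3)}\le C\|h\|_{L^2(\Omega)}.
\]
\end{coro}

The normalization step in our proofs is in the spirit of the treatment of affine Sobolev inequalities by Bullion-Gauthier \cite[Theorems 1.3 and 1.4]{BG}, which extends work of Huang and Li \cite{HL}. That treatment rests on two facts.
\begin{enumerate}
\item A Sobolev semi-norm attains its minimum on each $\mathrm{SL}_N$-orbit.
\item At a minimizer no direction is degenerate, since otherwise rescaling that direction would lower the semi-norm.
\end{enumerate}
An affine invariant inequality may then be checked in this one position, where crude Euclidean estimates suffice.

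\smallskip
We use a similar normalization for the normals of $K$. When $N\ge4$, we normalize sets of normals by solving extremal problems over ellipsoids (Lemma \ref{optimal}). When $N=3$, we normalize four normals at a time. The optimal position is then explicit: the four normal lines are the axes of a regular tetrahedron. In both cases, the missing multiplicity bound is replaced with the fact that an intersection of strictly convex sets has disjoint normal cones at distinct points.

\smallskip
This leads to two estimates without oscillation, which imply Theorems \ref{main3} and \ref{mainN}. We call a convex set \emph{regular} if it is isometric to the epigraph of a smooth function $\phi\colon\R^{N-1}\to\R$ with positive definite Hessian.

\begin{theo}\label{four}
There exists an absolute constant $C<\infty$ such that, for all regular convex sets $K_1,\dots,K_4\subset\R^3$ and all Borel functions $F,g_1,\dots,g_4\ge0$,
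\[
\int F(x_1+x_2+x_3+x_4)\prod_{k=1}^4g_k(x_k)\,d\mu_{K_k}(x_k)\le C\|F\|_{L^1(\R^3)}\prod_{k=1}^4\|g_k\|_{L^2(\mu_{K_k})}.
\]
\end{theo}

\begin{theo}\label{diff}
Let $N\ge4$ and $\gamma:=(N+1)/(N-1)$. There exist $\vartheta\in(1/2,1)$ and $C<\infty$, depending only on $N$, such that, for each regular convex set $K\subset\R^N$, each bounded Borel set $A\subset\partial K$, and each Borel set $E\subset\R^N$,
\[
(\mu_K\otimes\mu_K)\big(\{(x,x')\in A^2;\ x-x'\in E\}\big)\le C\mu_K(A)^{2-\gamma\vartheta}|E|^{\vartheta}.
\]
\end{theo}

Section \ref{prelim} contains the notation and the lemmas on normal cones and optimal ellipsoids. In Section \ref{appli}, we deduce Theorems \ref{main3} and \ref{mainN} from Theorems \ref{four} and \ref{diff}. The latter are proved in Sections \ref{dim3} and \ref{dimN}, respectively. Appendix \ref{approx} removes the regularity assumption.

\section{Convex sets: normal cones and optimal ellipsoids}\label{prelim}
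We adopt the following conventions.
\begin{enumerate}[(a)]
\item $|E|$ is the Lebesgue measure of $E$, and $\B$ is the closed unit ball of $\R^N$. Ellipsoids are centered at the origin.
\item $\widehat f(\xi):=\int e^{-2\pi ix\cdot\xi}f(x)\,dx$, and similarly for measures.
\item $X\lesssim Y$ means that $X\le CY$, with $C$ depending only on $N$ and, where it is present, on the parameter $\eps$. The latter will be chosen in terms of $N$.
\item $\cone(v_1,\dots,v_m):=\{t_1v_1+\dots+t_mv_m;\ t_j\ge0\}\setminus\{0\}$.
\item If $K$ is regular, $n(x)$ is its outer unit normal at $x\in\partial K$. The second fundamental form $\mathrm{II}_x(w):=d_xn(w)\cdot w$ is positive definite on the tangent space, with determinant $\kappa(x)$. The map $n$ is a diffeomorphism onto an open subset of an open hemisphere, and
\begin{equation}\label{strict}
n(x)\cdot(x'-x)<0,\ \forall\, x'\in K\setminus\{x\}.
\end{equation}
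The sets $z+K$ and $z-K$ are regular as well.
\end{enumerate}

\begin{lemma}\label{cones}
Let $K_1,\dots,K_m$ be regular convex sets, with outer normals $n_1,\dots,n_m$. The sets $\cone(n_1(x),\dots,n_m(x))$, $x\in\partial K_1\cap\dots\cap\partial K_m$, are pairwise disjoint.
\end{lemma}
\begin{proof}
By \eqref{strict}, a vector $y$ in the cones of two distinct points $x$ and $x'$ would satisfy both $y\cdot(x'-x)<0$ and $y\cdot(x-x')<0$.
\end{proof}

The next formula is classical; see, e.g., \cite[Lemma 3.3]{BG}.
\begin{lemma}\label{change}
If $\rho\ge0$ is Borel and positively homogeneous of degree $-N$, and $T\in\mathrm{GL}_N$, then $|\det T|\int_{\Sp^{N-1}}\rho\circ T\,d\sigma=\int_{\Sp^{N-1}}\rho\,d\sigma$.
\end{lemma}

We now place an arbitrary set in two positions in which no direction is degenerate. Item (1) below is a variant of a lemma of Christ \cite{Ch}, and item (2) is an affine form of Wolff's two-ends reduction \cite{Wo}. We set $\delta_0:=2^{-N/2-1}$.

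\begin{lemma}\label{optimal}
Let $0<\eps\le1/2$, and let $U\subset\R^N$ be a bounded Borel set with $|U|>0$. There exist $T_0,T_1\in\mathrm{GL}_N$ with the following properties.
\begin{enumerate}[(1)]
\item The number $G_0:=|\B|/|T_0U|$ is at least $1/2$, and
\[
|\{v\in T_0U\cap\B;\ |v\cdot\xi|>\delta_0\}|\gtrsim G_0^{-\eps}|T_0U|,\ \forall\,\xi\in\Sp^{N-1}.
\]
\item The set $V:=T_1U\cap\B$ satisfies $|V|\ge\frac14G_0^{-2\eps}|T_1U|$ and
\begin{equation}\label{slab}
|\{v\in V;\ |v\cdot\xi|\le\delta\}|\le(2^{N/2}\delta)^\eps|V|,\ \forall\,\delta>0,\ \forall\,\xi\in\Sp^{N-1}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For an ellipsoid $\cE$, set
\[
\Phi_0(\cE):=\frac{|U\cap\cE|}{|U|}+\frac12\Big(1+\frac{|\cE|}{|U|}\Big)^{-\eps},\qquad
\Phi_1(\cE):=\frac{|U\cap\cE|}{|U|}\Big(\frac{|\cE|}{|U|}\Big)^{-\eps}.
\]
An ellipsoid containing $U$ shows that $\sup\Phi_0>1$ and $\sup\Phi_1>0$. Moreover, $\Phi_1(\cE)\le(|U\cap\cE|/|U|)^{1-\eps}$. Hence, along a maximizing sequence for either functional, $|\cE|$ is bounded and $|U\cap\cE|$ eventually stays away from $0$. Since $U$ is bounded, the shortest semi-axis stays away from $0$, and thus the longest one is bounded. By continuity, each $\Phi_i$ has a maximizer $\cE_i$. We choose $T_i$ such that $T_i\cE_i=\B$. The functionals are unchanged when a linear isomorphism is applied to both $U$ and $\cE$, so $\B$ is a maximizer for the set $T_iU$.

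\smallskip
The set $\{v\in\B;\ |v\cdot\xi|\le\delta\}$ lies in an ellipsoid $\cE_{\xi,\delta}$ with semi-axes $\sqrt2\delta,\sqrt2,\dots,\sqrt2$, and thus of volume $2^{N/2}\delta|\B|$. We use this ellipsoid as a competitor.

\smallskip\noindent
(1) Since $\Phi_0(\cE_0)>1$, we have $G_0\ge|U\cap\cE_0|/|U|\ge1/2$. Comparing $\B$ with $\cE_{\xi,\delta_0}$, we find that
\[
\frac{|T_0U\cap\B|-|T_0U\cap\cE_{\xi,\delta_0}|}{|T_0U|}\ge\frac12\big[(1+G_0/2)^{-\eps}-(1+G_0)^{-\eps}\big]\gtrsim G_0^{-\eps}.
\]
(2) Comparing $\B$ with $\cE_{\xi,\delta}$ gives \eqref{slab}. With $\theta:=|V|/|T_1U|\le1$, we also have $\theta^{1/2}\ge\theta^{1-\eps}\ge\Phi_1(\cE_1)\ge\Phi_1(\cE_0)\ge G_0^{-\eps}/2$.
\end{proof}

\section{Consequences of Theorems \ref{four} and \ref{diff}}\label{appli}
By Lemma \ref{reg}, it suffices to prove Theorems \ref{main3} and \ref{mainN} for a regular set $K$. We write $\mu:=\mu_K$. The case $p=1$ of \eqref{univ} is trivial, so by interpolation we may assume that $p=4/3$. By duality, we have to prove that
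\begin{equation}\label{ext}
\|\widehat{g\mu}\|_{L^4}\lesssim\|g\|_{L^{q'}(\mu)},\quad\text{where }\frac1{q'}=1-\frac\gamma4\ \text{ and }\ \gamma=\frac{N+1}{N-1},
\end{equation}
for each bounded Borel function $g$ with compact support.

\begin{proof}[Proof of Theorem \ref{main3}]
Here $q'=2$. Let $F_\delta(z):=\delta^{-3}e^{-\pi|z|^2/\delta^2}$. We apply Theorem \ref{four} to $K,K,-K,-K$, and obtain
\[
\int_{\R^3}|\widehat{g\mu}(\xi)|^4e^{-\pi\delta^2|\xi|^2}d\xi\le\int F_\delta(x_1+x_2-x_3-x_4)\prod_{k=1}^4|g(x_k)|\,d\mu(x_k)\lesssim\|g\|_{L^2(\mu)}^4.
\]
Letting $\delta\to0$ gives \eqref{ext}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainN}]
It remains to consider $N\ge4$. For a bounded Borel set $A\subset\partial K$, let $R_A$ be the image of $(\1_A\mu)\otimes(\1_A\mu)$ under $(x,x')\mapsto x-x'$. By Theorem \ref{diff}, $R_A$ is a function, and its norm in weak $L^{1/(1-\vartheta)}$ is $\lesssim\mu(A)^{2-\gamma\vartheta}$. We also have $\|R_A\|_{L^1}=\mu(A)^2$. Since $\vartheta>1/2$, we may fix $r=r_N$ such that $2<r<1/(1-\vartheta)$. Interpolating the two bounds gives
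\[
\|R_A\|_{L^r}\lesssim\mu(A)^{2-\gamma/r'}\quad\text{and}\quad\|R_A\|_{L^{r'}}\lesssim\mu(A)^{2-\gamma/r}.
\]
In particular, $R_A\in L^2$. If $|g_1|\le\1_A$ and $|g_2|\le\1_{A'}$, then $|\widehat{g_1\mu}|^2$ and $|\widehat{g_2\mu}|^2$ are the Fourier transforms of functions dominated by $R_A$ and $R_{A'}$. By Plancherel's theorem and H\"older's inequality,
\begin{equation}\label{bil}
\|\widehat{g_1\mu}\,\widehat{g_2\mu}\|_{L^2}^2\le\int R_AR_{A'}\lesssim\mu(A)^{2/q'+2\tau}\mu(A')^{2/q'-2\tau},
\end{equation}
where $2\tau:=\gamma(1/2-1/r)>0$. Both exponents are positive, since $\gamma<2$.

\smallskip
We conclude with a dyadic decomposition, as in \cite{KT}. Let $g^*$ be the decreasing rearrangement of $|g|$ with respect to $\mu$. For $k\in\mathbb Z$, set
\[
A_k:=\{g^*(2^{k+1})<|g|\le g^*(2^k)\},\quad b_k:=2^{k/q'}g^*(2^k),\quad u_k:=\widehat{g\1_{A_k}\mu}.
\]
Then $\mu(A_k)\le2^{k+1}$, $\widehat{g\mu}=\sum_ku_k$, and $\sum_kb_k^{q'}\le2\|g\|_{L^{q'}(\mu)}^{q'}$. By \eqref{bil}, we have $\|u_ju_k\|_{L^2}\lesssim2^{-\tau|j-k|}b_jb_k$. Therefore,
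\begin{align*}
\|\widehat{g\mu}\|_{L^4}^4&\le24\sum_{j\le k\le l\le m}\|u_ju_m\|_{L^2}\|u_ku_l\|_{L^2}\\
&\lesssim\sum_{j\le k\le l\le m}2^{-\tau(m-j)}\big(b_j^4+b_k^4+b_l^4+b_m^4\big)\lesssim\sum_kb_k^4.
\end{align*}
Since $q'\le4$, this implies \eqref{ext}.
\end{proof}

\section{Proof of Theorem \ref{four}}\label{dim3}
The usual $L^4$ argument (see, e.g., \cite{Fo}) groups the four points into two pairs and applies the Cauchy--Schwarz inequality. Here we use all three groupings, with weights that depend on the four points.

\smallskip
In this section, $N=3$, $\eta:=1/10$, and $(i,j,k,l)$ denotes a permutation of $(1,2,3,4)$. Given $x_k\in\partial K_k$, we write $n_k$ and $\kappa_k$ for the normal and the curvature at $x_k$, and we set
\[
Q_k(y):=\mathrm{II}_{x_k}(n_k\times y),\ \forall\,y\in\R^3.
\]
This is a non-negative quadratic form with kernel $\R n_k$. Denoting its polar form by $Q_k(\cdot,\cdot)$, we have
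\begin{equation}\label{gram}
Q_k(y)Q_k(y')-Q_k(y,y')^2=\kappa_k\det(n_k,y,y')^2.
\end{equation}
Given a Borel function $\rho\colon\R^3\to[0,\infty]$, positively homogeneous of degree $-3$, we set
\begin{equation}\label{W}
W_{kl}[\rho]:=\int_0^1\big[(1-t)Q_k(n_l)+tQ_l(n_k)\big]\,\rho\big((1-t)n_k-tn_l\big)\,dt
\end{equation}
if $n_k\times n_l\neq0$, and $W_{kl}[\rho]:=0$ otherwise.

\begin{lemma}\label{sweep}
For each such $\rho$ and each Borel function $F\ge0$,
\[
\int_{\partial K_k\times\partial K_l}F(x_k+x_l)\,W_{kl}[\rho]\,d\sigma(x_k)\,d\sigma(x_l)\le\|F\|_{L^1}\int_{\Sp^2}\rho\,d\sigma.
\]
\end{lemma}

We are free to choose $\rho$ in terms of the other two points. If $n_i\times n_j\ne0$, we let
\begin{equation}\label{rho}
\rho_{ij}(y):=\frac{(\kappa_i\kappa_j)^{\eta/2}\,\big(Q_i(n_j)Q_j(n_i)\big)^{(1-\eta)/2}}{|\det(n_i,n_j,y)|^{1-2\eta}\,\big(Q_i(y)Q_j(y)\big)^{(1+\eta)/2}}\quad\text{and}\quad W_{kl}:=W_{kl}[\rho_{ij}].
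\end{equation}
The function $\rho_{ij}$ is even and positively homogeneous of degree $-3$. In particular, $W_{kl}=W_{lk}$.

\begin{lemma}\label{mass}
The integral $\int_{\Sp^2}\rho_{ij}\,d\sigma$ is a finite absolute constant.
\end{lemma}

\begin{prop}\label{point}
If any three of the vectors $n_1,\dots,n_4$ are linearly independent, then
\begin{equation}\label{pointwise}
(\kappa_1\kappa_2\kappa_3\kappa_4)^{1/4}\lesssim\max\{W_{12}W_{34},\,W_{13}W_{24},\,W_{14}W_{23}\}.
\end{equation}
\end{prop}

We first show that these three statements imply the theorem.

\begin{proof}[Proof of Theorem \ref{four}]
The Gauss maps are diffeomorphisms onto their images. Hence the assumption of Proposition \ref{point} holds for a.e.\ $(x_1,\dots,x_4)$. Set $f_k:=g_k\kappa_k^{1/8}$, so that $\|f_k\|_{L^2(\sigma)}=\|g_k\|_{L^2(\mu_{K_k})}$. By \eqref{pointwise}, the integral to be estimated is at most a constant times the sum of three terms of the form
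\[
\int F\,f_1f_2f_3f_4\,(W_{ij}W_{kl})^{1/2}\le\Big(\int F\,f_i^2f_j^2\,W_{kl}\Big)^{1/2}\Big(\int F\,f_k^2f_l^2\,W_{ij}\Big)^{1/2}.
\]
Here $F$ is evaluated at $x_1+\dots+x_4$, and we integrate with respect to the four surface measures. In the first factor, we integrate in $(x_k,x_l)$ first. By Lemma \ref{sweep}, applied to $F(x_i+x_j+\cdot)$, and Lemma \ref{mass}, this factor is $\lesssim\|F\|_{L^1}^{1/2}\|f_i\|_{L^2(\sigma)}\|f_j\|_{L^2(\sigma)}$. The second factor is estimated in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sweep}]
We work on the open set where $w:=n_k\times n_l\ne0$. Let $e:=w/|w|$, and complete $e$ to orthonormal bases $(e,e_k)$ and $(e,e_l)$ of the two tangent planes. Since $|\det(e,e_k,e_l)|=|w|$, the map $z=x_k+x_l$ is a submersion, and $d\sigma(x_k)\,d\sigma(x_l)=|w|^{-1}dL\,dz$. Here $L$ is the arclength of $x_k$ along the fiber $\Gamma_z$. We parametrize each component of $\Gamma_z$ by a variable $s$ such that $\dot x_k=w$ and $\dot x_l=-w$. Then $d\sigma(x_k)\,d\sigma(x_l)=ds\,dz$, and it suffices to prove that
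\begin{equation}\label{fiber}
\int_{\Gamma_z}W_{kl}[\rho]\,ds\le\int_{\Sp^2}\rho\,d\sigma,\ \forall\,z\in\R^3.
\end{equation}

Set $y(s,t):=(1-t)n_k-tn_l$. The outer normals of $K_k$ and $z-K_l$ at $x_k$ are $n_k$ and $-n_l$. By Lemma \ref{cones}, the map $(s,t,r)\mapsto ry(s,t)$ is injective on $\Gamma_z\times(0,1)\times(0,\infty)$. We have $\partial_ty\times y=w$ and $\partial_sy=(1-t)\,dn_k(w)+t\,dn_l(w)$. The Jacobian of this map is therefore
\[
r^2\,\partial_sy\cdot w=r^2\big[(1-t)Q_k(n_l)+tQ_l(n_k)\big].
\]
The integral of $\rho$ over the shell $\{y\in\R^3;\ 0\le\log|y|\le1\}$ is the right-hand side of \eqref{fiber}. By the change of variables formula, its integral over the part of the shell covered by our map is the left-hand side.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mass}]
Consider the linear map
\[
Ty=(X,Y,Z):=\big(\kappa_j^{-1/2}Q_j(y,n_i),\ \kappa_i^{-1/2}Q_i(y,n_j),\ \det(n_i,n_j,y)\big).
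\]
Evaluating $T$ on a basis $(n_i,n_j,y)$, we find that $|\det T|=Q_i(n_j)Q_j(n_i)(\kappa_i\kappa_j)^{-1/2}$. By \eqref{gram},
\[
X^2+Z^2=Q_j(y)Q_j(n_i)/\kappa_j\quad\text{and}\quad Y^2+Z^2=Q_i(y)Q_i(n_j)/\kappa_i.
\]
Thus $\rho_{ij}=|\det T|\,\rho_0\circ T$, where $\rho_0:=|Z|^{2\eta-1}[(X^2+Z^2)(Y^2+Z^2)]^{-(1+\eta)/2}$. Lemma \ref{change} and the central projection onto the planes $Z=\pm1$ give
\[
\int_{\Sp^2}\rho_{ij}\,d\sigma=\int_{\Sp^2}\rho_0\,d\sigma=2\Big(\int_\R(1+X^2)^{-(1+\eta)/2}\,dX\Big)^2<\infty.\qedhere
\]
\end{proof}

Once the normals are in optimal position, Proposition \ref{point} reduces to the following numerical inequality.

\begin{lemma}\label{numbers}
Let $c_1,\dots,c_4>0$, and let $a_{kl}\in(0,1]$ for $k\ne l$. Assume that, for each $k$, at most one of the three numbers $a_{kl}$ is less than $1/2$. Set $\delta_k:=\min_la_{kl}$ and
\[
J_{kl}:=(a_{kl}a_{lk})^{1-\eta}\int_0^1\frac{(1-t)c_ka_{kl}^2+tc_la_{lk}^2}{\big[((1-t)a_{ik}+ta_{il})((1-t)a_{jk}+ta_{jl})\big]^{1+\eta}}\,dt.
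\]
Then $P:=\max\{J_{12}J_{34},J_{13}J_{24},J_{14}J_{23}\}$ satisfies $P^2\gtrsim\prod_{k=1}^4c_k\delta_k^{4/5}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{point}]
Choose $\beta_1,\dots,\beta_4>0$ such that the vectors $m_k:=\beta_kn_k$ satisfy
\begin{equation}\label{rel}
\pm m_1\pm m_2\pm m_3\pm m_4=0
\end{equation}
for some choice of signs. The four numbers $|\det(m_i,m_j,m_k)|$ are then equal. Multiplying the $\beta_k$ by a common factor, we may assume that they equal $1$. In other words, up to a unimodular transformation, the four terms of \eqref{rel} are the vertices of a fixed regular tetrahedron.

\smallskip
In \eqref{W} and \eqref{rho}, let us replace each triple $(n_k,Q_k,\kappa_k)$ with
\[
(m_k,\widetilde Q_k,h_k^2):=(\beta_kn_k,\ \beta_k^3Q_k,\ \beta_k^4\kappa_k),
\]
and call the resulting weights $\widetilde W_{kl}$. Identity \eqref{gram} remains true. The numerator and the denominator of $\rho_{ij}$ are both multiplied by $(\beta_i\beta_j)^{(5-\eta)/2}$, so $\rho_{ij}$ is unchanged. By the substitution $u=t/(1-t)$,
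\[
W_{kl}=\int_0^\infty\big[Q_k(n_l)+uQ_l(n_k)\big]\rho_{ij}(n_k-un_l)\,du.
\]
Rescaling $u$ by $\beta_l/\beta_k$ in the same formula for $\widetilde W_{kl}$, we find that $\widetilde W_{kl}=\beta_k\beta_lW_{kl}$. Hence \eqref{pointwise} is equivalent to
\begin{equation}\label{normalized}
(h_1h_2h_3h_4)^{1/2}\lesssim\max\widetilde W_{ij}\widetilde W_{kl}.
\end{equation}

Set $d_{kl}:=\widetilde Q_k(m_l)^{1/2}$, $c_k:=\max_ld_{kl}^2$, and $a_{kl}:=c_k^{-1/2}d_{kl}$. The semi-norm $\widetilde Q_k^{1/2}$ vanishes at $m_k$. By \eqref{rel}, each of the three numbers $d_{kl}$, $l\neq k$, is thus at most the sum of the other two. So the assumption of Lemma \ref{numbers} holds. By \eqref{gram}, we have $h_k\le d_{ki}d_{kj}$, and thus $h_k/c_k\le\delta_k$.

\smallskip
For $y=(1-t)m_k-tm_l$, we have
\[
|\det(m_i,m_j,y)|\le1\quad\text{and}\quad\widetilde Q_i(y)^{1/2}\le c_i^{1/2}\big((1-t)a_{ik}+ta_{il}\big),
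\]
and similarly for $\widetilde Q_j$. We insert these bounds in $\widetilde W_{kl}$, and the analogous ones in $\widetilde W_{ij}$. Multiplying the results gives
\[
\widetilde W_{ij}\widetilde W_{kl}\ge J_{ij}J_{kl}\prod_{r=1}^4(h_r/c_r)^\eta.
\]
By Lemma \ref{numbers}, and since $2/5+\eta=1/2$,
\[
\max\widetilde W_{ij}\widetilde W_{kl}\gtrsim\prod_{r=1}^4c_r^{1/2}\delta_r^{2/5}(h_r/c_r)^{\eta}\ge\prod_{r=1}^4h_r^{1/2}.
\]
This is \eqref{normalized}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{numbers}]
By homogeneity, we may assume that $c_1c_2c_3c_4=1$. The denominator in $J_{kl}$ is at most $1$, so
\begin{equation}\label{crude}
J_{kl}\ge\tfrac12a_{kl}a_{lk}\big(c_ka_{kl}^2+c_la_{lk}^2\big)\ge(a_{kl}a_{lk})^2(c_kc_l)^{1/2}.
\end{equation}
For each $k$, choose $\tau(k)\neq k$ such that $a_{k\tau(k)}=\delta_k$, and draw an arrow from $k$ to $\tau(k)$. We have $a_{kl}\ge1/2$ whenever $l\ne\tau(k)$. If one of the three groupings $\{i,j\},\{k,l\}$ has no arrow inside either pair, then $P\gtrsim1$ by \eqref{crude}, and we are done.

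\smallskip
Otherwise, pick one arrow in each grouping. Any two of these three edges meet, so they form a triangle or a star. Exactly one arrow leaves each vertex. Hence a triangle is cyclically oriented, and we label $4$ the remaining vertex and $1:=\tau(4)$. In the case of a star, we label $1$ its center. In both cases, we label $2:=\tau(1)$. After exchanging $3$ and $4$ if necessary in the second case, we obtain
\[
\tau(1)=2,\quad\tau(3)=\tau(4)=1,\quad\tau(2)\in\{1,3\}.
\]

\noindent\textit{Case 1: $\tau(2)=3$.} By \eqref{crude},
\[
J_{12}\gtrsim\delta_1c_2,\quad J_{34}\gtrsim c_3,\quad J_{13}\gtrsim\delta_3c_1,\quad J_{24}\gtrsim c_4,\quad J_{14}J_{23}\gtrsim(\delta_2\delta_4)^2.
\]
Thus $P^2\gtrsim\delta_1\delta_3$ and $P^2\gtrsim(\delta_2\delta_4)^4$. The geometric mean of these bounds, with weights $4/5$ and $1/5$, gives the conclusion.

\smallskip\noindent
\textit{Case 2: $\tau(2)=1$.} We may assume that $\delta_3\ge\delta_4$. Set $r:=\max\{\delta_2,\delta_3\}$ and $y_l:=\delta_l/r\le1$ for $l=2,3,4$. It suffices to prove that
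\begin{equation}\label{target}
P^2\gtrsim r^{12/5}(\delta_1y_3^2)^{4/5}.
\end{equation}
Let $\{i,j,l\}=\{2,3,4\}$. By \eqref{crude}, $J_{ij}\gtrsim c_i+c_j$. In $J_{1l}$, we only integrate over $0<t<r/2$, where the denominator is at most $(2r)^{2+2\eta}$. This gives
\[
J_{1l}\gtrsim(a_{1l}\delta_l)^{1-\eta}r^{-2-2\eta}\big(c_1a_{1l}^2r+c_l\delta_l^2r^2\big)\ge a_{1l}y_l\,r^{-3\eta}\big(c_1a_{1l}^2+c_ly_l^2r^3\big).
\]
Recall that $a_{12}=\delta_1$, $a_{13}\ge1/2$, and $3-6\eta=12/5$. We deduce that
\begin{align*}
P^2&\ge(J_{13}J_{24})^2\gtrsim r^{12/5}y_3^4,\\
P^2&\ge J_{12}J_{34}J_{13}J_{24}\gtrsim(\delta_1y_2^3r^{3-3\eta}c_2)\,c_3\,(y_3r^{-3\eta}c_1)\,c_4=r^{12/5}\delta_1y_2^3y_3.
\end{align*}
If $y_3=1$, the first bound implies \eqref{target}. Otherwise $y_2=1$, and \eqref{target} is the geometric mean of the two bounds, with weights $1/5$ and $4/5$.
\end{proof}

\section{Proof of Theorem \ref{diff}}\label{dimN}
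In this section, $N\ge4$. Following Oberlin \cite{Ob1,Ob3}, we use the change of variables \eqref{Psi} and order the points by their curvature. Instead of counting the preimages of a point under $\Psi$, we weight each one by the measure of its normal cone. We therefore need a single probability measure that gives sufficient mass to many cones. This problem is related to that of weak $\eps$-nets \cite{ABFK}.

\smallskip
Let $V\subset\R^N$ be a bounded Borel set of positive measure. For $1\le k\le N$, we set
\[
Z_k^V:=t_1z_1+\dots+t_kz_k,
\]
where the $z_i$ are uniform in $V$, the $t_i$ are standard real Gaussians, and all these variables are independent. We let $\lambda_V$ be the average of the laws of $Z_1^V,\dots,Z_N^V$. If $V\subset\Sigma$, then
\begin{equation}\label{dom}
\lambda_\Sigma(\cdot)\ge\frac1N\Big(\frac{|V|}{|\Sigma|}\Big)^k\,\Prob(Z_k^V\in\cdot),\ \forall\,1\le k\le N.
\end{equation}

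\begin{prop}\label{select}
There exists $s=s_N\in(0,N-2)$ with the following property. Let $U\subset\Sigma\subset\R^N$ be bounded Borel sets with $|U|=\alpha|\Sigma|>0$, and let $u\in\R^N$. Assume that some linear form $\ell$ satisfies $0<\ell\le\ell(u)$ on $U$. Then
\[
\mathcal I:=\int_{U^{N-1}}|\det(u,v_2,\dots,v_N)|\,\lambda_\Sigma\big(\cone(u,v_2,\dots,v_N)\big)\,dv_2\dots dv_N\gtrsim\alpha^s|U|^N.
\]
\end{prop}

We postpone the proof of this proposition and derive the theorem.

\begin{proof}[Proof of Theorem \ref{diff}]
Let $\mu:=\mu_K$ and $\nu(x):=\kappa(x)^{-1/(N+1)}n(x)$. Since $K$ is regular, there is a linear form $\ell$ such that $\ell\circ\nu>0$. The Gauss map has Jacobian $\kappa$. Hence, by polar coordinates, the injective map $(x,t)\mapsto t\nu(x)$ carries the measure $t^{N-1}dt\,d\mu(x)$ on $\partial K\times(0,1)$ to the Lebesgue measure on its image. In particular, for each Borel set $A'\subset\partial K$, the set
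\[
\Sigma(A'):=\{t\nu(x);\ x\in A',\ 0<t<1\}
\]
has measure $\mu(A')/N$. We may assume that $\mu(A)>0$, and we let $\lambda:=\lambda_{\Sigma(A)}$.

\smallskip
With respect to the surface measures, the Jacobian of $\Psi$ is $|\det(n(x_1),\dots,n(x_N))|$. To see this, consider the linear map of $(\R^N)^N$ given by
\[
(w_1,\dots,w_N)\mapsto\big(w_1-w_2,\dots,w_1-w_N,\ n(x_1)\cdot w_1,\dots,n(x_N)\cdot w_N\big).
\]
Splitting each $w_j$ into tangential and normal parts shows that its determinant is, up to sign, the Jacobian of $\Psi$. Using the variables $w_1$ and $w_1-w_j$ shows that it is $\pm\det(n(x_1),\dots,n(x_N))$. With respect to $\mu^{\otimes N}$, the Jacobian of $\Psi$ is thus $|\det(\nu_1,\dots,\nu_N)|$, where $\nu_j:=\nu(x_j)$.

\smallskip
The preimages of $(y_2,\dots,y_N)$ correspond to the points $x_1$ common to the boundaries of $K,y_2+K,\dots,y_N+K$. By Lemma \ref{cones}, their cones $\cone(\nu_1,\dots,\nu_N)$ are disjoint, so their $\lambda$-measures add up to at most $1$. The area formula gives
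\begin{equation}\label{area}
\int_{(\partial K)^N}\prod_{j=2}^N\1_E(x_1-x_j)\,|\det(\nu_1,\dots,\nu_N)|\,\lambda\big(\cone(\nu_1,\dots,\nu_N)\big)\,d\mu^{\otimes N}\le|E|^{N-1}.
\end{equation}

For $x\in A$, set
\[
A_x:=\{x'\in A;\ x-x'\in E,\ \ell(\nu(x'))\le\ell(\nu(x))\}\quad\text{and}\quad\alpha(x):=\mu(A_x)/\mu(A).
\]
In \eqref{area}, fix $x_1=x$ with $\alpha(x)>0$. The integral over $(x_2,\dots,x_N)\in A_x^{N-1}$ equals $(N+1)^{N-1}\mathcal I$, where $\mathcal I$ is the quantity in Proposition \ref{select} for $\Sigma=\Sigma(A)$, $U=\Sigma(A_x)$, and $u=\nu(x)$. Consequently,
\[
\mu(A)^N\int_A\alpha(x)^{N+s}\,d\mu(x)\lesssim|E|^{N-1}.
\]
Let $\vartheta:=(N-1)/(N+s)$, which lies in $(1/2,1)$ because $0<s<N-2$. By H\"older's inequality,
\[
\int_A\mu(A_x)\,d\mu(x)\lesssim\mu(A)^2\Big(\frac{|E|^{N-1}}{\mu(A)^{N+1}}\Big)^{1/(N+s)}=\mu(A)^{2-\gamma\vartheta}|E|^\vartheta.
\]
This accounts for the pairs with $\ell(\nu(x'))\le\ell(\nu(x))$. For the other pairs, we exchange $x$ and $x'$ and replace $E$ with $-E$.
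\end{proof}

The main step in the proof of Proposition \ref{select} concerns sets in optimal position.

\begin{lemma}\label{normal}
Let $0<\eps\le1/2$. Let $V\subset\B$ be a Borel set of positive measure satisfying \eqref{slab}, and set $G:=|\B|/|V|$. Let $u\in\R^N$, and assume that some linear form $\ell$ satisfies $0<\ell\le\ell(u)$ on $V$. Let $v_1,v_2,\dots$ be independent and uniform in $V$, and independent of $Z_k^V$. Set
\[
M_k:=\mathbb E\big[\,|\det(u,v_2,\dots,v_N)|\ \1_{\{Z_k^V\in\cone(u,v_2,\dots,v_N)\}}\big].
\]
Then
\[
\max_{1\le k\le N-2}M_k\gtrsim1\quad\text{and}\quad M_1\gtrsim G^{-b},
\]
where the exponent $b\ge2$ depends only on $N$, and not on $\eps$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{select}]
Let $0<\eps\le1/(4N)$ be a number to be chosen. Let $T_0$, $T_1$, and $G_0$ be given by Lemma \ref{optimal} for the set $U$. The ratio $X:=\mathcal I/|U|^N$ and the hypotheses are unchanged when a linear isomorphism is applied to $\Sigma$, $U$, and $u$. We estimate $X$ in each of the two positions.

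\smallskip\noindent
\textit{Step 1: the position $T_0$.} We may assume that $T_0$ is the identity. By Lemma \ref{optimal} (1), some $v\in U$ satisfies $\ell(v)>\delta_0|\ell|$. Hence $|u|\ge\delta_0$.

Choose $v_2,\dots,v_N$ successively in $U\cap\B$, each at distance at least $\delta_0$ from the span of $u$ and of the previous ones. By the same lemma, the set of these choices has measure $\gtrsim(G_0^{-\eps}|U|)^{N-1}$. For each of them, $|\det(u,v_2,\dots,v_N)|\ge\delta_0^N$. Moreover, $|\cone(u,v_2,\dots,v_N)\cap\B|\gtrsim1$, as one sees from the simplex with vertices $0,u/|u|,v_2,\dots,v_N$.

Likewise, $N$ independent uniform points $z_1,\dots,z_N$ of $U$ lie in $\B$ and satisfy $|\det(z_1,\dots,z_N)|\ge\delta_0^N$ with probability $\gtrsim G_0^{-N\eps}$. For such points, the Gaussian vector $\sum t_iz_i$ has density $\gtrsim1$ on $\B$. By \eqref{dom}, each of the above cones has $\lambda_\Sigma$-measure $\gtrsim\alpha^NG_0^{-N\eps}$. Since $|U|=|\B|/G_0$ and $G_0\ge1/2$, we obtain
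\begin{equation}\label{first}
X\gtrsim\alpha^NG_0^{1-2N\eps}\gtrsim\alpha^NG_0^{1/2}.
\end{equation}

\noindent
\textit{Step 2: the position $T_1$.} We now assume that $T_1$ is the identity. Let $V:=U\cap\B$, $\theta:=|V|/|U|\gtrsim G_0^{-2\eps}$, and $G:=|\B|/|V|$. By \eqref{dom}, we have $\mathcal I\gtrsim(\alpha\theta)^k|V|^{N-1}M_k$ for each $k$. Lemma \ref{normal} then gives
\[
X\gtrsim\theta^N\max\big\{(\alpha\theta)^{N-2}G,\ \alpha\theta\,G^{1-b}\big\}.
\]
We take the geometric mean of the two terms, with weights $1-1/b$ and $1/b$. The powers of $G$ cancel, and we find that
\begin{equation}\label{second}
X\gtrsim\theta^N(\alpha\theta)^{s_0}\gtrsim\alpha^{s_0}G_0^{-4N\eps},\quad\text{where }s_0:=N-2-\frac{N-3}{b}.
\end{equation}

\noindent
\textit{Step 3: the choice of $\eps$.} Multiplying \eqref{second} by \eqref{first} raised to the power $8N\eps$, we get $X\gtrsim\alpha^s$ with $s:=(s_0+8N^2\eps)/(1+8N\eps)$. Since $N\ge4$, we have $0<s_0<N-2$, and $s_0$ does not depend on $\eps$. Thus $s<N-2$ if $\eps=\eps_N$ is small enough.
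\end{proof}

\begin{proof}[Proof of Lemma \ref{normal}]
Write $Z_k:=Z_k^V$, and set
\[
m:=2^N,\quad a:=N(m+1),\quad p_k:=\Prob\big(Z_k\in\cone(v_1,\dots,v_m)\big).
\]

\noindent\textit{Claim 1.} We have $\max_{k\le N-2}p_k\gtrsim1$.

\smallskip\noindent\textit{Claim 2.} We have $p_1\gtrsim G^{-a}$.

\smallskip
Let us assume these claims for the moment. If $z\in\cone(v_1,\dots,v_m)$, let $t\ge0$ be the largest number such that $z-tu$ lies in the closure of this cone. It exists because $\ell(u)>0$ and $\ell\ge0$ on the cone. The point $z-tu$ lies in a face of dimension at most $N-1$. By Carath\'eodory's theorem, it is a non-negative combination of $N-1$ of the $v_j$. By symmetry, it follows that
\begin{equation}\label{exchange}
\Prob\big(Z_k\in\cone(u,v_2,\dots,v_N)\big)\ge2^{-m}p_k.
\end{equation}

By \eqref{slab}, some $v\in V$ satisfies $\ell(v)\gtrsim|\ell|$, so $|u|\gtrsim1$. By \eqref{slab} and the inclusion $V\subset\B$, the probability that $v_j$ lies within distance $\delta$ of a given proper linear subspace is $\lesssim\min\{\delta^\eps,G\delta\}$. Choosing the points one at a time, we find that
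\begin{equation}\label{smalldet}
\Prob\big(|\det(u,v_2,\dots,v_N)|<|u|\delta^{N-1}\big)\lesssim\min\{\delta^\eps,G\delta\}.
\end{equation}
We combine \eqref{exchange} and \eqref{smalldet}. Claim 1, with $\delta$ a small constant, gives the first assertion of the lemma. Claim 2, with $\delta$ a small multiple of $G^{-a-1}$, gives the second one, with $b:=a+(N-1)(a+1)$.

\smallskip\noindent
\textit{Proof of Claim 1.} For $c>0$, let $\mathcal K$ be the set of all $w=(w_1,\dots,w_m)\in\B^m$ such that any $N$ of the $w_j$ have determinant at least $c$ in absolute value, and all the $w_j$ lie in some closed half-space whose boundary contains $0$. This set is compact. Arguing as for \eqref{smalldet}, we may fix $c\gtrsim1$ such that $(v_1,\dots,v_m)\in\mathcal K$ with probability at least $1/2$. For $w\in\mathcal K$, set
\[
H(w):=\sum_{\substack{I\subset\{1,\dots,m\}\\1\le\#I\le N-2}}\Prob\Big(\sum_{i\in I}t_iw_i\in\operatorname{int}\cone\big((w_j)_{j\notin I}\big)\Big),
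\]
where the $t_i$ are independent standard Gaussians. Each condition is open in $(t,w)$, so $H$ is lower semicontinuous.

We check that $H>0$ on $\mathcal K$ by means of a Radon partition. The linear relation between $w_1,\dots,w_{N+1}$ has no zero coefficient. Its coefficients do not all have the same sign, since otherwise these vectors would lie in the boundary of the half-space. We may therefore write
\[
\sum_{i\in I}c_iw_i=\sum_{j\in J}c_jw_j,
\]
with positive coefficients, where $I$ and $J$ partition $\{1,\dots,N+1\}$ and $1\le\#I\le\lfloor(N+1)/2\rfloor\le N-2$. Write also $\sum_{j>N+1}w_j=\sum_{i\le N+1}y_iw_i$. For small $\tau>0$, all the coefficients in the identity
\[
\sum_{i\in I}(c_i+\tau y_i)w_i=\sum_{j\in J}(c_j-\tau y_j)w_j+\tau\sum_{j>N+1}w_j
\]
are positive. The $w_j$ with $j\notin I$ span $\R^N$, so this vector is interior to their cone. Hence $H(w)>0$.

By compactness, $\min_{\mathcal K}H$ is a positive number depending only on $N$ and $\eps$. Taking $w=(v_1,\dots,v_m)$ and averaging, we obtain $\frac12\min_{\mathcal K}H\le2^m\max_{k\le N-2}p_k$.

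\smallskip\noindent
\textit{Proof of Claim 2.} Consider the open cubes of the grid $r\mathbb Z^N$, where $0<r\le1$. At most $C_1r^{-N}$ of them meet $\B$, with $C_1$ depending only on $N$. Call a cube $D$ \emph{heavy} if $\Prob(v_1\in D)\ge r^N/(2C_1)$. The heavy cubes carry probability at least $1/2$, and each one carries at most $Gr^N/|\B|$. Their number is therefore $\gtrsim G^{-1}r^{-N}$.

For each $\omega\in\{-1,1\}^N$, the heavy cubes lie in $\lesssim r^{1-N}$ chains of the form $(D+jr\omega)_{j\in\mathbb Z}$. Each chain has at most one last heavy cube. We take for $r$ a small multiple of $1/G$. Then some heavy cube $D$ is not last for any $\omega$. That is, for each $\omega$ there is a heavy cube $D_\omega=D+j_\omega r\omega$ with $j_\omega\ge1$.

If $z\in D$ and $w_\omega\in D_\omega$ for each $\omega$, then every open orthant contains one of the vectors $w_\omega-z$. Hence $z$ lies in the convex hull of the $m$ points $w_\omega$. Since $t_1>0$ with probability $1/2$, we conclude that
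\[
p_1\ge\tfrac12\big(r^N/(2C_1)\big)^{m+1}\gtrsim G^{-a}.\qedhere
\]
\end{proof}

\appendix
\section{From regular to arbitrary convex sets}\label{approx}
We use the following form of Alexandrov's theorem; see \cite[Chapter 6]{EG}. A convex function $\phi$ has a second order Taylor expansion at almost every point, and the resulting Hessian $D^2\phi$ is the density of the absolutely continuous part of its distributional Hessian. Consequently, if $\chi_\delta$ is a standard mollifier, then $D^2(\phi*\chi_\delta)\to D^2\phi$ a.e.\ as $\delta\to0$. On the graph of $\phi$, we have $\kappa=(1+|\nabla\phi|^2)^{-(N+1)/2}\det D^2\phi$, so the affine surface measure is $(\det D^2\phi)^{1/(N+1)}d\xi$.

\begin{lemma}\label{reg}
Let $1\le p,q<\infty$. If \eqref{univ} holds with a constant $C$ for all regular convex sets, then it holds with the constant $(2N)^{1/q}C$ for all convex sets.
\end{lemma}

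\begin{proof}
Let $\phi\colon\R^{N-1}\to\R$ be convex. The epigraph of $\phi_\delta:=\phi*\chi_\delta+\delta|\xi|^2$ is regular. As $\delta\to0$, we have $\phi_\delta\to\phi$ everywhere and $D^2\phi_\delta\to D^2\phi$ a.e. Since $\widehat f$ is continuous, Fatou's lemma gives
\begin{equation}\label{graph}
\int|\widehat f(\xi,\phi(\xi))|^q\big(\det D^2\phi(\xi)\big)^{1/(N+1)}d\xi\le C^q\|f\|_{L^p}^q.
\end{equation}

Suppose next that $\phi$ is only defined on an open convex set $\Omega$, and let $\Omega'\Subset\Omega$ be open. The supremum of the affine functions supporting $\phi$ at points of $\Omega'$ is a finite convex function on $\R^{N-1}$ that agrees with $\phi$ on $\Omega'$. Thus \eqref{graph} holds with the integral over $\Omega'$, and hence with the integral over $\Omega$.

\smallskip
Finally, let $K$ be any convex set. At almost every point of $\partial K$, the outer normal is unique. If its last coordinate is negative, then the point lies on the graph of the convex function $\xi\mapsto\inf\{t;\ (\xi,t)\in K\}$, defined on the projection of the interior of $K$. The same holds for the other coordinates and for the opposite sign. Up to a null set, $\partial K$ is therefore covered by at most $2N$ such graphs, and we apply \eqref{graph} to each of them.
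\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} F. Abi-Khuzam and B. Shayya, \emph{Fourier restriction to convex surfaces of revolution in $\R^3$}, Publ. Mat. 50 (2006), 71--85.
\bibitem{ABFK} N. Alon, I. B\'ar\'any, Z. F\"uredi, and D. Kleitman, \emph{Point selections and weak $\eps$-nets for convex hulls}, Combin. Probab. Comput. 1 (1992), 189--200.
\bibitem{BG} T. Bullion-Gauthier, \emph{Higher-order affine Sobolev inequalities}, arXiv preprint, June 2025.
\bibitem{CKZ1} A. Carbery, C. Kenig, and S. Ziesler, \emph{Restriction for flat surfaces of revolution in $\R^3$}, Proc. Amer. Math. Soc. 135 (2007), 1905--1914.
\bibitem{CKZ2} A. Carbery, C. Kenig, and S. Ziesler, \emph{Restriction for homogeneous polynomial surfaces in $\R^3$}, Trans. Amer. Math. Soc. 365 (2013), 2367--2407.
\bibitem{CZ} A. Carbery and S. Ziesler, \emph{Restriction and decay for flat hypersurfaces}, Publ. Mat. 46 (2002), 405--434.
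\bibitem{Ch} M. Christ, \emph{Quasiextremals for a Radon-like transform}, arXiv preprint, 2011.
\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.
\bibitem{Fo} D. Foschi, \emph{Maximizers for the Strichartz inequality}, J. Eur. Math. Soc. 9 (2007), 739--774.
\bibitem{HL} Q. Huang and A.-J. Li, \emph{Optimal Sobolev norms in the affine class}, J. Math. Anal. Appl. 436 (2016), 568--585.
\bibitem{IL} A. Iosevich and G. Lu, \emph{Sharpness results and Knapp's homogeneity argument}, Canad. Math. Bull. 43 (2000), 63--68.
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.
\bibitem{LO} S. Lee and S. Oh, \emph{Damping oscillatory integrals of convex analytic functions}, arXiv:2505.15492.
\bibitem{Li} J. Li, \emph{$L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$}, arXiv:2210.15015.
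\bibitem{Ob1} D. M. Oberlin, \emph{Convolution with measures on hypersurfaces}, Math. Proc. Cambridge Philos. Soc. 129 (2000), 517--526.
\bibitem{Ob2} D. M. Oberlin, \emph{A uniform Fourier restriction theorem for surfaces in $\R^3$}, Proc. Amer. Math. Soc. 132 (2004), 1195--1199.
\bibitem{Ob3} D. M. Oberlin, \emph{A uniform Fourier restriction theorem for surfaces in $\R^d$}, Proc. Amer. Math. Soc. 140 (2012), 263--265; arXiv:1010.0531.
\bibitem{Pa} L. Palle, \emph{Strichartz estimates for mixed homogeneous surfaces in three dimensions}, arXiv:2004.07751.
\bibitem{Sh} B. Shayya, \emph{Affine restriction for radial surfaces}, Math. Z. 262 (2009), 41--55.
\bibitem{Sj} P. Sj\"olin, \emph{Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$}, Studia Math. 51 (1974), 169--182.
\bibitem{St} B. Stovall, \emph{Linear and bilinear restriction to certain rotationally symmetric hypersurfaces}, arXiv:1710.07683.
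\bibitem{To} P. A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. 81 (1975), 477--478.
\bibitem{Wo} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana 11 (1995), 651--674.
\end{thebibliography}
\end{document}
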